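# Almost maximal volume implies Lipschitz closeness to the round sphere, at the optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed $n$-manifold with $\mathrm{Ric}\ge n-1$ and small relative volume deficit $\delta$ admits a canonical $(1+C_n\delta)$-bi-Lipschitz diffeomorphism onto the round sphere. The linear rate is optimal for every such manifold. The same method gives $(1+\eta)$-bi-Lipschitz charts on almost Euclidean balls. It also shows that, under a lower Ricci bound, Gromov–Hausdorff convergence to a closed manifold of the same dimension implies Lipschitz convergence.

## 1. Introduction

Manifolds are smooth and connected, and $n\ge2$. For a closed manifold $(M^n,g)$ with $\mathrm{Ric}\ge n-1$, put
$$\delta(M)=1-\mathrm{Vol}(M)/\mathrm{Vol}(S^n).$$
Let $f=(f_1,\dots,f_{n+1})$ consist of orthogonal eigenfunctions for the first $n+1$ positive eigenvalues $\lambda_i$, each with mean square $1/(n+1)$.

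### Previous results

* If $\delta(M)$ is small, then $M$ is Gromov–Hausdorff close to $S^n$ (Colding [C1]), and is diffeomorphic and bi-Hölder equivalent to it (Cheeger–Colding [CC2]). Aubry [A] bounded $d_{GH}(M,S^n)$ by a dimension-dependent power of $\delta(M)$.
* Wang and Zhao [WZ] proved that $\tilde f=f/|f|$ is a diffeomorphism with
$$(1-\eta)d(x,y)^{1+\eta}\le d(\tilde f(x),\tilde f(y))\le(1+\eta)d(x,y)\qquad(d(x,y)\le 1),$$
where $\eta\to0$ as $\delta(M)\to0$. They also showed that $\tilde f$ is not uniformly bi-Lipschitz. Honda and Peng [HP] extended this estimate to RCD spaces close to any closed manifold.
* A 2026 preprint of OpenAI [O] proves that every regular point of a noncollapsed $\mathrm{RCD}(K,n)$ space has an $L_n$-bi-Lipschitz chart, for a dimensional constant $L_n$. That theorem is local and does not give a constant close to $1$.

Almost isometries are known under a lower *sectional* curvature bound; see [OSY], and [JL] for quantitative versions.

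### New results

**Theorem A.** There are $\delta_n>0$ and $C_n<\infty$ with the following property. If $\mathrm{Ric}\ge n-1$ and $\delta=\delta(M)\le\delta_n$, there is a smooth diffeomorphism $\mathcal F:M\to S^n$ such that
$$(1-C_n\delta)\,d(x,y)\le d(\mathcal F(x),\mathcal F(y))\le(1+C_n\delta)\,d(x,y)\qquad\text{for all }x,y\in M.$$
The construction depends only on $g$ and $f$. Replacing $f$ by another choice $Of$, with $O\in O(n+1)$, replaces $\mathcal F$ by $O\mathcal F$. In particular $\mathcal F$ is equivariant under the isometry group of $M$.

The rate is optimal for **every** $M$. Indeed, by comparing volumes, an $L$-bi-Lipschitz homeomorphism $M\to S^n$ has $L\ge(1-\delta)^{-1/n}\ge1+\delta/n$.

Theorem A also gives $d_{GH}(M,S^n)\le C\delta$, which is optimal for rescaled round spheres. By min–max it gives $|\lambda_k(M)/\lambda_k(S^n)-1|\le C\delta$ for all $k\geq1$, with $C$ independent of $k$.

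**Theorem B.** For each $\eta>0$ there is $\delta(n,\eta)>0$ with the following property. Let $X^n$ be complete, with $\mathrm{Ric}\ge-\delta$ and $|B(p,1)|\ge(1-\delta)\omega_n$. Put $r_0=10^{-4}$. Then there is a smooth $(1+\eta)$-bi-Lipschitz embedding $F:B(p,r_0)\to\mathbb R^n$ whose image contains $B(F(p),r_0/2)$.

By volume convergence and Arzelà–Ascoli, every regular point of a noncollapsed Ricci limit space therefore has $(1+\eta)$-bi-Lipschitz charts for every $\eta>0$. This sharpens [O] for these spaces. General RCD spaces are not treated here.

**Theorem C.** Let $M_0$ be a closed Riemannian $n$-manifold and let $\eta>0$. Every closed $n$-manifold with $\mathrm{Ric}\ge-(n-1)$ that is sufficiently Gromov–Hausdorff close to $M_0$ is $(1+\eta)$-bi-Lipschitz diffeomorphic to $M_0$.

### Method

As in [O], we modify harmonic coordinates one scale at a time, using a directional form of the sharp cone splitting of [CJN]. A single-scale version of Lemma 6 appears in [O]. It is proved there with related ingredients: Poisson replacements, affine approximation of radial derivatives and a transport argument.

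Two further ingredients give a constant close to $1$.

1. Lemma 5 shows that the Bochner energy in a given direction cannot drop quickly between scales unless the volume ratio changes. The directional estimate therefore controls all larger scales at once.
2. In the spirit of Nash's iteration, each step in Section 5 corrects the metric error left by the previous step. The part that cannot be corrected is summable by Bishop–Gromov.

## 2. Setting and standard facts

Fix a dimension $m\ge2$. Constants $C$ depend only on $m$, unless a subscript shows further dependence. The symbol $\varepsilon$ denotes quantities that depend only on $m$ and $\delta$ and tend to $0$ with $\delta$. We write $\operatorname{av}_B$ for the mean over $B$.

For quadratic forms, $|S|\le K$ means $|S(v)|\le K(v)$ for all $v$. By polarization it implies $|S(v,w)|\le\sqrt{K(v)K(w)}$.

In Sections 2 and 3 we assume the following, with $\delta>0$ small.

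> **(H)** The ball $B_*=B(x_0,1000)$ has compact closure in $(X^m,g)$, and $\mathrm{Ric}\ge-\delta$ on it. Whenever $d(x,x_0)+r\le1000$, we have $|B(x,r)|\ge(1-\delta)\omega_mr^m$. The map $u:B_*\to\mathbb R^m$ is harmonic and $\operatorname{av}_{B_*}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le\delta$.

Centres lie in $B(x_0,10)$, and radii are at most $10$ unless stated otherwise. When $x$ is fixed we omit it and write $B_r=B(x,r)$. We call $(y,s)$ a *neighbour* of $(x,r)$ if $d(x,y)\le10r$ and $r/10\le s\le10r$. Put $\beta=1/16$.

For a covector $\ell\in(\mathbb R^m)^*$ let $u_\ell=\ell\circ u$. Let $G_{x,r}(\ell)$ be the mean of $|\nabla u_\ell|^2$ with respect to the weight $(r-d_x)_+$, where $d_x=d(x,\cdot)$.

We use three standard local facts.

**(S1)** (See [CC1], [Ch].) Balls are doubling and satisfy uniform Poincaré and Sobolev inequalities. There are cutoff functions with $r|\nabla\chi|+r^2|\Delta\chi|\le C$. If $\Delta h=c$ is constant on $B_{2r}$, then
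$$\sup_{B_r}(|h|+r|\nabla h|)\le C(\operatorname{av}_{B_{2r}}|h|+|c|r^2).$$

**(S2)** If $\psi\in W^{1,2}_0(B_r)$ and $-\Delta\psi=\mu$ is a finite measure, then
$$\int(|\psi|+r|\nabla\psi|)\le Cr^2|\mu|(B_r),\qquad \int|\nabla\psi|^2\le\|\psi\|_\infty|\mu|(B_r).$$
This is Stampacchia's estimate, obtained by testing with truncations of $\psi$ and using the Sobolev inequality.

**(S3)** For $r\le20$ the form $G_{x,r}$ is positive definite. On $B(x,20r)$ the map $U=G_{x,r}^{-1/2}(u-u(x))$ is an $\varepsilon r$-Gromov–Hausdorff approximation to a Euclidean ball, with
$$|\nabla U|\le C,\qquad \operatorname{av}|\langle\nabla U_i,\nabla U_j\rangle-\delta_{ij}|\le\varepsilon .$$
This follows from almost volume rigidity [C2], [CC1] and the transformation theorem [CJN, Theorem 7.2], as used in the proof of [CJN, Theorem 7.10].

Thus $G_{y,s}$ and $G_{x,r}$ agree up to a factor $1+\varepsilon$ for neighbours. Iterating this, and using (S1),
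$$G_{x,r}\le CG_{x,R},\qquad G_{x,R}\le C(R/r)^\beta G_{x,r}\qquad(r\le R).\tag{1}$$
In particular $du$ is invertible, since $\nabla u_\ell(x)=0$ would force $G_{x,r}(\ell)=O(r^2)$.

### Bochner energy

Put $\mathrm{Ric}^+=\mathrm{Ric}+2\delta g$, so that $|\mathrm{Ric}|\le \mathrm{Ric}^+$. Put $\Gamma(v)=|\nabla^2v|^2+\mathrm{Ric}^+(\nabla v)$. For harmonic $v$,
$$\Delta|\nabla v|^2=2\Gamma(v)-4\delta|\nabla v|^2,\qquad \big|\Delta|\nabla v|^2\big|\le2\Gamma(v).\tag{2}$$
Testing with a cutoff gives, for any constant $c$,
$$r^2\operatorname{av}_{B_r}\Gamma(v)\le C\operatorname{av}_{B_{2r}}\big(\big||\nabla v|^2-c\big|+\delta r^2|\nabla v|^2\big).\tag{3}$$
Define
$$E_{x,r}(\ell)=r^2\operatorname{av}_{B(x,r)}\Gamma(u_\ell),\qquad \mathcal E_{x,r}(\ell)=\delta r^{1/4}|\ell|^2+\int_r^{20}(r/s)^{1/4}E_{x,s}(\ell)\frac{ds}s .$$
By (3), $E_r\le\varepsilon G_r$, and $E_r(\ell)\le C_c\delta|\ell|^2$ when $r\ge c>0$. Together with (1) and inclusions of balls, this gives, for $R\geq r$ and for neighbours $(y,s)$ of $(x,r)$,
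$$E_r\le C\mathcal E_r,\quad \mathcal E_r\le\varepsilon G_r,\quad \mathcal E_R\le(R/r)^{1/4}\mathcal E_r,\quad \mathcal E_{y,s}\le C\mathcal E_{x,r}.\tag{4}$$

### The volume defect

Let $\Theta_x(s)=s^{-m}|B(x,s)|$ and
$$D_{x,r}=\delta r^\beta+\int_0^1\min(s/r,r/s)^\beta\,|\Theta_x(s)-\Theta_x(2s)|\frac{ds}s .$$
This is positive and continuous in $(x,r)$. Put $Z_x=\nabla(d_x^2/2)$, and let $\mu_x$ be the measure $m\,\mathrm{vol}-\operatorname{div}Z_x$.

Laplacian comparison gives $\mu_x\ge-C\delta d_x^2\,\mathrm{vol}$, and $\mu_x(B_s)=-s^{m+1}\Theta_x'(s)$ for almost every $s$. So $\Theta_x(s)-C\delta s^2$ is nonincreasing, and by (H) the total variation of $\Theta_x$ on $(0,400]$ is at most $C\delta$. Averaging the formula for $\mu_x(B_t)$ over $t\in[s,2s]$ also gives
$$|\mu_x|(B_s)\le Cs^m(|\Theta_x(s)-\Theta_x(2s)|+\delta s^2).$$
Consequently, for $r\le200$ and $0<\tau\le1/2$,
$$|\mu_x|(B_r)\le Cr^mD_r,\qquad D_s\le\max(s/r,r/s)^\beta D_r,\qquad \sum_{k\ge0}D_{\tau^k}\le C\delta.\tag{5}$$
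Also $D_r\le C\delta$.

"Rescaling to $r=1$" means dividing distances and $u$ by $r$. The values of $G,E,\mathcal E,D$ are kept, and the curvature parameter becomes $\delta r^2\le CD_r$.

### Two approximation tools

**Lemma 1.** Let $0<\eta<1/4$, and let $\delta$ be small depending on $\eta$. For each harmonic $h$ on $B_r$ there is an affine function $a$ with
$$\sup_{B_{\eta r}}|h-a\circ u|\le C\eta^2\operatorname{av}_{B_r}|h|.$$

*Proof.* Otherwise take counterexamples with $\delta\to0$, rescaled so that $r=1$ and $\operatorname{av}|h|=1$. By (S1) and (S3), along a subsequence, $U$ converges to Euclidean coordinates and $h$ converges locally uniformly to a Euclidean harmonic function. Taylor's theorem for the limit gives a contradiction. ∎

We also use Campanato's iteration. Suppose that $\omega\ge0$ satisfies $\omega(s')\le C(s/s')^C\omega(s)$ for $s'\le s$, and that
$$\omega(\eta s)\le\eta^{1/2}\omega(s)+(s/r)^{1/4}a\qquad(r\le s\le10).$$
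Summing a geometric series along $s=10\eta^j$ gives
$$\omega(r)\le C_\eta\,(r^{1/2}\omega(10)+a).\tag{6}$$

## 3. Estimates for harmonic coordinates

**Lemma 2.** We have
$$\operatorname{av}_{B(x,20r)}\big||\nabla u_\ell|^2-G_{x,r}(\ell)\big|\le C\mathcal E_{x,r}(\ell).$$
For neighbours, $|G_{y,s}-G_{x,r}|\le Cr^{-1}(d(x,y)+|r-s|)\,\mathcal E_{x,r}$.

*Proof.* Let $\omega(s)=\inf_c\operatorname{av}_{B_s}\big||\nabla u_\ell|^2-c\big|$. By (2) and (S2), $|\nabla u_\ell|^2$ differs from a harmonic function on $B_s$ by at most $CE_s(\ell)$ in mean. Hence (S1) gives
$$\omega(\eta s)\le C\eta\,\omega(s)+C_\eta E_s(\ell).$$
Also $\omega(10)\le C\delta|\ell|^2$. Fix $\eta$ with $C\eta\le\eta^{1/2}$. Then (4) and (6) give $\omega(r)\le C\mathcal E_r(\ell)$. Apply this at radius $20r$, or use (H) if $20r>10$.

The normalized weights defining $G_{x,r}$ and $G_{y,s}$ are supported in the closure of $B(x,20r)$ and bounded by $Cr^{-m}$. They differ pointwise by at most $Cr^{-m-1}(d(x,y)+|r-s|)$. Both claims follow. ∎

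**Lemma 3.** Fix $(x,r)$ and rescale to $r=1$. There is a function $\rho$ on $B_{20}$ with $\Delta\rho=m$ and the following property. Put
$$\psi=d_x^2/2-\rho,\qquad H=\nabla^2\rho-g,\qquad w=|\nabla\rho|^2-2\rho .$$
Then $|\rho|+|\nabla\rho|\le C$ and $|\psi|\le\varepsilon$ on $B_6$, and
$$\int_{B_6}\big(|\psi|+|\nabla\psi|+|\nabla\psi|^2+|w|+|H|^2+\mathrm{Ric}^+(\nabla\rho)\big)\le CD_r.$$

*Proof.* Solve $\Delta\rho=m$ with boundary value $200$. Then $\rho$ is bounded by Moser iteration, and $|\nabla\rho|\le C$ on $B_{10}$. Since $-\Delta\psi=\mu_x$, the integral bounds on $\psi$ follow from (S2) and (5). The Lipschitz bound then gives $|\psi|\le\varepsilon$ on $B_6$.

The identity $w=2\psi-2\langle Z,\nabla\psi\rangle+|\nabla\psi|^2$ bounds $\int_{B_{20}}|w|$. Finally, test Bochner's formula $\frac12\Delta w=|H|^2+\mathrm{Ric}(\nabla\rho)$ with a cutoff. ∎

For harmonic $v$, direct differentiation gives
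$$\nabla w=2H\nabla\rho,\qquad \tfrac12\Delta\langle\nabla\rho,\nabla v\rangle=\operatorname{div}(H\nabla v)=\langle H,\nabla^2v\rangle+\mathrm{Ric}(\nabla\rho,\nabla v).\tag{7}$$

### Frequency identities

Fix $x$ and let $r\le1$. Put $\varphi(t)=(1-t)_+^4$ and $\varphi_j=(-1)^j\varphi^{(j)}(d_x^2/2r^2)$. These functions are supported in $B_{2r}$, and $\nabla\varphi_j=-r^{-2}\varphi_{j+1}Z$.

Put $v=u_\ell-u_\ell(x)$ and $e=Zv-v$. Define the following quadratic forms in $\ell$:
$$I=r^{2-m}\!\int\varphi_0\Gamma(v),\qquad P=r^{-m-2}\!\int\varphi_2\,ve,\qquad N=r^{-m-2}\!\int\varphi_2\,e^2 .$$
Note that $C^{-1}E_r\le I\le CE_{2r}$.

Since $v$ is harmonic, for Lipschitz $q$ we have
$$\int\varphi_2\,q\,Zv=r^2\int\varphi_1\langle\nabla q,\nabla v\rangle.\tag{8}$$
So the polarization of $P$ is $P(\ell,\ell')=r^{-m-2}\int\varphi_2v'e$, where $v'=u_{\ell'}-u_{\ell'}(x)$. Integration by parts also gives
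$$r\partial_r\Big(r^{-m}\!\int\varphi_jq\Big)=r^{-m}\!\int\varphi_jZq-r^{-m}\!\int\varphi_jq\,d\mu_x.\tag{9}$$

Take $j=2$ and $q=v$ in (9). The first term on the right vanishes, by (8) with $q=1$. Integrating from $0$ to $r$ and using (5), we get
$$\Big|\int\varphi_2e\Big|=\Big|\int\varphi_2v\Big|\le Cr^{m+1}D_r\,G_r(\ell)^{1/2}.\tag{10}$$

**Lemma 4.** Evaluated at any $\ell$,
$$|I-P-N|+|r\partial_rP-2N|\le C\big(D_rG_r+\sqrt{D_rG_rE_{2r}}\big).$$

*Proof.* Put $J=r^{-m}\int\varphi_1|\nabla v|^2$ and $V=r^{-m-2}\int\varphi_2v^2$. By (8), $P=J-V$. By (9), (5) and (2),
$$r\partial_rV=2P+O(D_rG_r),\qquad r\partial_rJ=2I+O(D_rG_r).$$
It therefore suffices to show that $r\partial_rJ=2P+2N$ up to the stated error. Rescale so that $r=1$ and $G_r(\ell)=1$, and write $D=D_r$. Direct differentiation gives
$$r\partial_rJ=\int(\varphi_2|Z|^2-m\varphi_1)|\nabla v|^2.$$

The tensor $|\nabla v|^2g-2\,dv\otimes dv$ is divergence free. Testing it with the field $\varphi_1\nabla\rho$, and using $\int_{B_6}|\nabla\rho-Z|\le CD$, gives
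$$\int\varphi_1\big[(m-2)|\nabla v|^2-2H(\nabla v,\nabla v)\big]=\int\varphi_2\big[|Z|^2|\nabla v|^2-2(Zv)^2\big]+O(D).$$
Since $\int\varphi_2(Zv)^2-J=P+N$, it follows that
$$r\partial_rJ=2P+2N-2\int\varphi_1H(\nabla v,\nabla v)+O(D).$$
Integrate the last integral by parts and use $Z=\nabla\rho+\nabla\psi$:
$$\int\varphi_1H(\nabla v,\nabla v)=-\int\varphi_1v\operatorname{div}(H\nabla v)+\int\varphi_2vH(\nabla\psi,\nabla v)+\frac12\int\varphi_2v\langle\nabla w,\nabla v\rangle.$$
By (7), Lemma 3 and Cauchy–Schwarz, the first term is $O(\sqrt{DE_{2r}})$ and the second is $O(D)$. The third equals $-\frac12\int w\langle\nabla(\varphi_2v),\nabla v\rangle$, which is $O(D)$. ∎

**Lemma 5 (slow variation).** For $r\le1$, we have $\mathcal E_r\le C(E_{2r}+D_rG_r)$.

*Proof.* **Step 1: $e$ is nearly affine in $u$.** On $B_s$, with $\rho$ taken at scale $s$, write
$$e=e_1+\langle\nabla\psi,\nabla v\rangle,\qquad e_1=\langle\nabla\rho,\nabla v\rangle-v.$$
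We have $\nabla e_1=H\nabla v+\nabla^2v\,\nabla\rho$. The Poincaré inequality and Lemma 3 give
$$\inf_c\operatorname{av}_{B_s}|e-c|^2\le Cs^2(E_s+D_sG_s)(\ell).\tag{11}$$
With $s=2r$ and (10), this shows that $N\le\varepsilon G_r$.

By (7), $\Delta e_1=2\operatorname{div}(H\nabla v)$. Harmonic replacement shows that $e$ differs from a harmonic function on $B_s$ by at most $Cs\sqrt{D_sG_s(\ell)}$ in quadratic mean. Put
$$\omega(s)=s^{-1}\inf_{a\text{ affine}}\big(\operatorname{av}_{B_s}|e-a\circ u|^2\big)^{1/2}.$$
Lemma 1 gives $\omega(\eta s)\le C\eta\,\omega(s)+C_\eta\sqrt{D_sG_s(\ell)}$, and (11) gives $\omega(10)\le C\sqrt\delta|\ell|$. By (1), (5) and (6),
$$\omega(2r)\le C\sqrt{D_rG_r(\ell)}.\tag{12}$$

**Step 2: $N\le\varepsilon E_{2r}+CD_rG_r$.** Rescale so that $r=1$ and $G_r(\ell)=1$. By (S3), the functions $1,U_1,\dots,U_m$ have a uniformly nondegenerate Gram matrix in $L^2(\varphi_2\,d\mathrm{vol})$. By (12), $e$ lies within $C\sqrt D$ of their span. By (10), its scalar product with $1$ is $O(D)$.

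Its scalar product with $U_i$ is $P(\ell,\ell')$ for some $\ell'$ with $G_r(\ell')=1$. Lemma 4 gives $|I-P-N|\le C\sqrt D\,G_r$. Since $0\le I,N\le\varepsilon G_r$,
$$|P(\ell,\ell')|\le\varepsilon\sqrt{I(\ell)}+\varepsilon\sqrt{N(\ell)}+C\sqrt D .$$
Thus $\sqrt N\le\varepsilon\sqrt I+\varepsilon\sqrt N+C\sqrt D$, which proves the claim.

**Step 3.** Fix $\ell$ and a small $\eta>0$. By Step 2 and Lemma 4, for small $\delta$,
$$|I(s)-P(s)|+|s\partial_sP(s)|\le b(s):=\eta E_{2s}+C_\eta D_sG_s\qquad(s\le1).$$
So for $r\le R\le1$,
$$I(R)\le I(r)+b(r)+b(R)+\int_r^Rb(s)\frac{ds}s .$$
Integrate against $(r/R)^{1/4}dR/R$. Since $D_sG_s\le C(s/r)^{1/8}D_rG_r$, we obtain
$$\int_r^1(r/R)^{1/4}E_R\frac{dR}R\le CE_{2r}+C\eta\,\mathcal E_r+C_\eta D_rG_r.$$
The rest of $\mathcal E_r(\ell)$ is at most $C\delta r^{1/4}|\ell|^2\le CD_rG_r(\ell)$. Choose $\eta$ with $C\eta\le1/2$ and absorb. ∎

**Lemma 6 (directional estimate).** If $d(x,y)\le r$ and $\xi=u(y)-u(x)$, then
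$$\mathcal E_{x,r}(G_{x,r}^{-1}\xi)\le Cr^2(D_{x,r}+D_{y,r}).$$

*Proof.* Let $T\geq100$ be a dimensional constant, chosen below. If $Tr>1$, then $\mathcal E_{x,r}\le C_T\delta|\cdot|^2$ and the claim is immediate. Otherwise rescale to $r=1$ and put $D=D_{x,r}+D_{y,r}$. Balls are centred at $x$.

Take $\rho_x,\rho_y$ from Lemma 3 at scale $T$. The function $h=\rho_x-\rho_y$ is harmonic, and on $B_{5T}$ it satisfies $|\nabla h|\le C_T$ and $\int\Gamma(h)\le C_TD$.

**Step 1: $h$ is close to some $u_\ell$ with small $\mathcal E(\ell)$.** Choose $\ell$ so that, with $h_1=h-u_\ell$, the field $\nabla h_1$ is orthogonal in $L^2(B_T)$ to all $\nabla u_i$. Then $G_1(\ell)\le C_T$. Put
$$\theta^2=\operatorname{av}_{B_T}|\nabla h_1|^2,\qquad \zeta^2=T^2\operatorname{av}_{B_T}|\nabla^2h_1|^2.$$

Let $U$ be the normalized map at scale $T$. The $L^1$ Poincaré inequality gives $\operatorname{av}_{B_T}|\langle\nabla h_1,\nabla U_i\rangle|\le C\zeta+\varepsilon\theta$. Outside a set of relative measure $\varepsilon$, the $\nabla U_i$ form an almost orthonormal frame. Hence $\operatorname{av}_{B_T}|\nabla h_1|\le C\zeta+\varepsilon\theta$. The $L^2$ Poincaré inequality for $|\nabla h_1|$ now gives $\theta\le C\zeta$. By (4),
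$$\theta^2\le C_TD+CE_T(\ell)\le C_TD+CT^{1/4}\mathcal E_1(\ell).\tag{13}$$

By Lemma 1 with $\eta=8/T$, and (S1), there is $\ell_1$ with $|\nabla(h_1-u_{\ell_1})|\le C\theta/T$ on $B_4$ and $G_1(\ell_1)\le C\theta^2$. Write $u_\ell=h-(h_1-u_{\ell_1})-u_{\ell_1}$ and use (3):
$$E_2(\ell)\le C_TD+C(T^{-2}+\varepsilon)\theta^2 .$$
Combining this with Lemma 5 and (13),
$$\mathcal E_1(\ell)\le C_TD+C(T^{-2}+\varepsilon)T^{1/4}\mathcal E_1(\ell).$$
Fix $T$ large, and then take $\delta$ small. We get $\mathcal E_1(\ell)+\theta^2\le CD$. Polarizing Lemma 2 then gives, whenever $G_1(\ell')=1$,
$$\int_{B_5}\big|\langle\nabla h,\nabla u_{\ell'}\rangle-G_1(\ell,\ell')\big|\le C\sqrt D.\tag{14}$$

**Step 2: identification of $\ell$.** Put $c=\operatorname{av}_{B_1}|\nabla h|^2$. Since $|Z_x-Z_y|\le3$ on $B_1$, Lemma 3 gives $c\le10$. The Poincaré inequality gives $\int_{B_5}\big||\nabla h|^2-c\big|\le C\sqrt D$. For $0\le t\le1$ let
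$$\rho_t=(1-t)\rho_x+t\rho_y-\tfrac12t(1-t)c .$$
A direct computation gives
$$\partial_t\rho_t+\langle\nabla h,\nabla\rho_t\rangle=\tfrac12(w_x-w_y)+(\tfrac12-t)(|\nabla h|^2-c),$$
which is $O(\sqrt D)$ in $L^1(B_5)$.

Since $\rho_t\ge\frac12(d_x-1)_+^2-2$, the function $\chi_t=\varphi''(\rho_t)$ on $B_5$ is supported in $B_4$. As $h$ is harmonic, for smooth $q$ with $|q|\le C$ on $B_5$,
$$\frac d{dt}\int\chi_tq=\int\chi_t\langle\nabla h,\nabla q\rangle+O(\sqrt D).\tag{15}$$
Taking $q=1$ gives $\int\chi_t=a_0+O(\sqrt D)$, where $C^{-1}\le a_0\le C$.

Now take $q=u_{\ell'}-u_{\ell'}(x)$ with $G_1(\ell')=1$. The functions $\chi_0$ and $\chi_1$ differ by $O(D)$ in $L^1$ from the weights $\varphi_2$ centred at $x$ and $y$. So (10) gives
$$\int\chi_0q=O(D),\qquad \int\chi_1q=a_0\,\ell'(\xi)+O(\sqrt D).$$
Integrating (15) and using (14), we find $|\ell'(\xi)-G_1(\ell,\ell')|\le C\sqrt D$. Hence $G_1(G_1^{-1}\xi-\ell)\le CD$. Since $\mathcal E_1\le G_1$ and $\mathcal E_1(\ell)\le CD$, the lemma follows. ∎

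From now on we identify each tangent space with $\mathbb R^m$ through $du$. For $v\in\mathbb R^m$, let $\partial_v$ be the vector field with $\partial_vu=v$. Define
$$g_{x,r}=G_{x,r}^{-1},\qquad Q_{x,r}(v)=\mathcal E_{x,r}(G_{x,r}^{-1}v).$$

**Proposition 7.**

1. $Q_{x,r}\le\varepsilon g_{x,r}$. For neighbours, $g_{y,s}\le2g_{x,r}$, $Q_{y,s}\le CQ_{x,r}$, and
$$|g_{y,s}-g_{x,r}|\le Cr^{-1}(d(x,y)+|r-s|)\,Q_{x,r}.$$
2. For $r\le R$, we have $g_{x,R}\le Cg_{x,r}$ and $Q_{x,R}\le C(R/r)^{1/3}Q_{x,r}$.
3. For $r\le1$ and $d(x,y)\le10r$,
$$Q_{x,r}(u(x)-u(y))\le Cr\,d(x,y)\,(D_{x,r}+D_{y,r}).$$
4. As $r\to0$, we have $g_{x,r}\to g$, $Q_{x,r}\to0$ and $D_{x,r}\to0$ uniformly in $x$. The rate may depend on $X$.

*Proof.* Write $G=G_{x,r}$, $G'=G_{y,s}$ and $\mathcal E=\mathcal E_{x,r}$. Put $\ell=G^{-1}v$ and $\ell'=G'^{-1}v$. Then
$$G'(\ell'-\ell,\cdot)=(G-G')(\ell,\cdot),\qquad g_{y,s}(v)-g_{x,r}(v)=(G-G')(\ell,\ell').$$
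The first identity, Lemma 2 and $\mathcal E\le\varepsilon G'$ give $\mathcal E(\ell'-\ell)\le\varepsilon\mathcal E(\ell)$. So $\mathcal E(\ell')\le(1+\varepsilon)\mathcal E(\ell)$. With the second identity and (4), this proves part 1.

It also gives $Q_{x,2r}\le2^{1/4}(1+\varepsilon)Q_{x,r}$. Together with (1), this proves part 2.

For part 3, apply Lemma 6 at radius $d=d(x,y)$. If $d\le r$, passing to radius $r$ costs a factor $C(r/d)^{1/3+\beta}\le Cr/d$, by part 2 and (5). If $d\ge r$, use part 1 and (5).

Part 4 follows from the smoothness of $X$ and $u$. ∎

## 4. The cone over $M$

Let $M$ be as in Theorem A, with $\delta=\delta(M)>0$ small. By [C1], [C2] and [CC3], as $\delta\to0$, $M$ converges to $S^n$ in the measured Gromov–Hausdorff sense, together with its eigenvalues and eigenfunctions. In particular
$$\lambda_{n+2}>\lambda_{n+1},\qquad \big||f|-1\big|\le\varepsilon,\qquad |\nabla f|\le C.$$

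**Lemma 8.** We have $n\le\lambda_i\le n+C\delta$ for $1\le i\le n+1$, and
$$\operatorname{av}_M|\langle\nabla f_i,\nabla f_j\rangle+f_if_j-\delta_{ij}|\le C\delta.$$

*Proof.* By Bishop's inequality, the push-forward of volume under $d_p$ is dominated by the corresponding measure for $S^n$. Their masses have ratio $1-\delta$. So means of bounded functions of $d_p$ agree with the spherical means up to $O(\delta)$.

Lichnerowicz's bound $\lambda_1\geq n$ shows that the form $q(\phi)=\operatorname{av}|\nabla\phi|^2-n\operatorname{Var}\phi$ is nonnegative. By the above, $q(\cos d_p)\le C\delta$. Choose $p_1,\dots,p_{n+1}$ corresponding to an orthonormal basis of $\mathbb R^{n+1}$. The covariance matrix of the functions $\cos d_{p_i}$ is close to $\mathrm{Id}/(n+1)$. Thus $q\le C\delta\operatorname{Var}$ on their span, and min–max gives $\lambda_{n+1}\le n+C\delta$.

Let $\phi=\sum c_if_i$ with $|c|=1$, and put $w=|\nabla\phi|^2+\phi^2$. Then $\Delta\phi+n\phi=O(\delta)$ in $C^1$. Bochner's formula, with $|\nabla^2\phi|^2\ge(\Delta\phi)^2/n$, gives $\Delta w\ge-C\delta$. Since $\int\Delta w=0$, we get $\operatorname{av}|\Delta w|\le C\delta$.

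Under $\mathrm{Ric}\ge n-1$, the standard heat kernel bounds show that the Green operator has norm at most $C$ on $L^1$. Also $\operatorname{av}w=1+O(\delta)$. Hence $\operatorname{av}|w-1|\le C\delta$. Now polarize. ∎

Let $X=(0,\infty)\times M$ be the metric cone, with radial coordinate $|x|$ and dimension $m=n+1$. It has $\mathrm{Ric}\ge0$.

A ball avoiding the vertex meets each level set of $|x|$ in a ball of $M$, whose angular radius is the same as in the Euclidean case. So Bishop–Gromov on $M$ gives $|B(x,r)|\ge(1-\delta)\omega_mr^m$.

Define $a_i>0$ by $a_i(a_i+n-1)=\lambda_i$, so that $a_i=1+O(\delta)$. The functions $u_i=|x|^{a_i}f_i$ are harmonic, and
$$\langle\nabla u_i,\nabla u_j\rangle=|x|^{a_i+a_j-2}(a_ia_jf_if_j+\langle\nabla f_i,\nabla f_j\rangle).$$
By Lemma 8, (H) holds at every $x_0$ with $|x_0|=2000$, with $C\delta$ in place of $\delta$. In Section 5 we call this parameter $\delta$ again.

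Define $\Phi$ on $\mathbb R^m\setminus\{0\}$ by $\Phi((t^{a_i}\omega_i)_i)=t\omega$, for $t>0$ and $\omega\in S^n$. It depends smoothly on the $a_i$. So it is $C\delta$-close to the identity in $C^2$ on $\{500\le|\xi|\le4000\}$, which contains $u(B_*)$. The map $\Phi\circ u$ is homogeneous of degree one.

## 5. The correction scheme

We treat two cases together. The constant $\tau\le1/10$ is chosen below.

* **Ball case.** Assume (H). Put $r_k(x)=\tau^k$, $\Omega_k=B(x_0,4+2\tau^k)$ and $F_0=u$.
* **Cone case.** Let $X$ be the cone of Section 4. Put $r_k(x)=\tau^k|x|/2000$, $\Omega_k=X$ and $F_0=\Phi\circ u$.

Let $g_E$ denote the Euclidean metric.

**Proposition 9.** For small $\delta$ there is a smooth map $F$ into $\mathbb R^m$ with
$$|F^*g_E-g|\le C\delta\,g.$$
In the ball case it is defined on $B(x_0,4)$. In the cone case it is defined on $X$ and is homogeneous of degree one.

*Proof.* Let $g_k,Q_k,D_k$ be the fields whose values at $x$ are $g_{x,r},Q_{x,r},D_{x,r}$ with $r=r_k(x)$.

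In the cone case, the tensor $g_k$ scales like $g$ under dilations. There we define $Q_k,D_k$ in this way only on $\{|x|=2000\}$, and extend them so that $Q_k$ scales like $g$ and $D_k$ is dilation invariant. Within distance $10$ of that level set, the extensions are comparable, up to a factor $C$, to the quantities of Sections 2 and 3. Indeed, a bounded dilation changes only $\delta$, the norm $|\ell|$ and the upper limits of integration, by bounded factors. The terms $\delta r^{1/4}|\ell|^2$ and $\delta r^\beta$ dominate the change in the limits.

So Proposition 7 and (5) apply in both cases. The construction below commutes with dilations, so in the cone case it suffices to check estimates when $|x|=2000$.

For a constant $b\ge1$, put
$$K_k=Q_k+bD_kg_k .$$
Then $K_k\le\kappa^2g_k$, where $\kappa\to0$ as $\delta\to0$ for fixed $b$. We will choose $\tau$, a constant $A\ge1$, $b$ and $\delta$, in this order. Until they are fixed, $C$ is independent of all four, and $C_\tau$ may depend on $\tau$.

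### Induction hypotheses

Consider $x,y\in\Omega_k$ with $t=d(x,y)/r_k(x)\le1$. Put $\bar K_k=K_k|_x+K_k|_y$. For a function $a$, write $a\preceq_k B$ if
$$|a(x)|,\ |a(y)|\le B\quad\text{and}\quad|a(x)-a(y)|\le Bt^{1/2}.$$
If $a\preceq_kB$ and $a'\preceq_kB'$, then $aa'\preceq_k2BB'$.

We construct smooth maps $F_k:\Omega_k\to\mathbb R^m$ and symmetric tensors $S_k,W_k$. For all such pairs $x,y$ and all $v\in\mathbb R^m$, they satisfy
$$g_k=F_k^*g_E+S_k+W_k,\qquad |W_k|\le C_*\sum_{j=1}^kD_jg_j,\tag{I1}$$
$$S_k(v)\preceq_kA\bar K_k(v),\tag{I2}$$
$$|\partial_vF_k(x)-\partial_vF_k(y)|\le t^{1/2}\bar K_k(v)^{1/2}.\tag{I3}$$
Here $C_*$ depends only on $m,\tau,A,b$. The tensor $S_k$ is the error still to be corrected, and $W_k$ is the error we keep.

By (5) and Proposition 7(2), these hypotheses imply
$$|W_k|\le CC_*\delta\,g_k,\qquad|S_k|\le2AK_k.\tag{16}$$
In particular $F_k^*g_E\ge g_k/2$ for small $\delta$, uniformly in $k$.

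For $k=0$ take $W_0=0$. The functions $g_0(v)-|v|^2$ and $\partial_vF_0-v$ are bounded by $C\delta|v|^2$ and $C\delta|v|$ respectively, and so are their Lipschitz constants. This follows from (H), Proposition 7(1) with $Q_0\le C\delta g_0$, and the bound on $\Phi$. Since $K_0\ge\delta g_0$, the hypotheses hold for $A\ge C$ and small $\delta$.

### A partition of unity

Assume (I1)–(I3) at level $k$, and write $r_z=r_{k+1}(z)$. Fix a smooth $\chi\ge0$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
$$\tilde\phi_z=\chi\big(r_z^{-2}\,g_{k+1}|_z(u-u(z))\big)\quad\text{on }B(z,r_z),$$
and extend it by zero. By (S3), $\tilde\phi_z$ is smooth, compactly supported in $B(z,r_z)$, and equal to $1$ on $B(z,r_z/3)$. In the ball case $z$ ranges over $B(x_0,8)$.

Let $\nu_z$ be normalized volume on the nonempty open set
$$\Big\{p\in B(z,r_z):\ D_{k+1}(p)<2\inf_{B(z,r_z)}D_{k+1}\Big\}.\tag{17}$$
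On pairs $(z,p)$ use the measure $d\nu=r_z^{-m}\,d\nu_z(p)\,d\mathrm{vol}(z)$. Put $\phi_z=\tilde\phi_z/\int\tilde\phi_{z'}\,d\nu$.

Then $\int\phi_z\,d\nu=1$ on $\Omega_k$. The pairs with a given point in $B(z,r_z)$ have $\nu$-measure at most $C$. The gradient bound in (S3) gives
$$\phi_z+r_z|\nabla\phi_z|\le C,\qquad r_z|\partial_v\phi_z|+r_z^2|\nabla\partial_v\phi_z|\le C\,g_{k+1}|_z(v)^{1/2}.\tag{18}$$

### The correction at a point $p$

Write $K,Q,D$ for the values of $K_{k+1},Q_{k+1},D_{k+1}$ at $p\in\Omega_k$, and put $S=S_k|_p$. By (16), (5) and Proposition 7(2), $|S|\le C_\tau AK$.

Let $\Pi=K^{-1}Q$. In a $g_{k+1}$-orthonormal basis that diagonalizes $Q$, with eigenvalues $q_i$, the map $\Pi$ is diagonal with entries $q_i/(q_i+bD)$. Hence
$$K(\Pi w)\le Q(w),\qquad K(v-\tfrac12\Pi v)\le K(v),\qquad K(v-\Pi v)\le bD\,g_{k+1}(v).$$
Define
$$\Lambda_p(v,w)=S(v-\tfrac12\Pi v,\Pi w),\qquad R_p(v)=S(v-\Pi v).$$
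Then $2\Lambda_p(v,v)=S(v)-R_p(v)$, and
$$|\Lambda_p(v,w)|\le C_\tau A\sqrt{K(v)Q(w)},\qquad|R_p|\le C_\tau AbD\,g_{k+1}|_p.\tag{19}$$
The second argument of $\Lambda_p$ is measured by $Q$ alone. This is what makes the iteration close.

Define a linear map $L_p$ by $\langle\partial_vF_k(p),L_pw\rangle=\Lambda_p(v,w)$ for all $v,w$. Since $F_k^*g_E\ge g_k/2\ge g_{k+1}/C_\tau$, it is well defined and
$$|L_pw|\le C_\tau A\kappa\sqrt{Q(w)}.\tag{20}$$

Put $\xi_p=u-u(p)$. On $\Omega_{k+1}$ define
$$F_{k+1}=F_k+\int\phi_zL_p\xi_p\,d\nu,\qquad W_{k+1}=W_k+\int\phi_zR_p\,d\nu,$$
and define $S_{k+1}$ by the identity in (I1). Only points $p\in\Omega_k$ occur, and $F_{k+1}$ is smooth.

If $\phi_z(x)\ne0$, then $D_{k+1}(p)\le2D_{k+1}(x)$ by (17). So (19) gives the bound in (I1) at level $k+1$, with $C_*=C_\tau Ab$.

### The new error

Put $Y=\partial_v(\phi_zL_p\xi_p)=\phi_zL_pv+(\partial_v\phi_z)L_p\xi_p$. Expanding $|\partial_vF_{k+1}|^2$ gives
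$$\begin{aligned}S_{k+1}(v)={}&(g_{k+1}-g_k)(v)+\int\phi_z\,(S_k-S_k|_p)(v)\,d\nu-2\int(\partial_v\phi_z)\Lambda_p(v,\xi_p)\,d\nu\\&-2\int\langle\partial_vF_k-\partial_vF_k(p),Y\rangle\,d\nu-\Big|\int Y\,d\nu\Big|^2.\end{aligned}\tag{21}$$

Fix $x,y\in\Omega_{k+1}$ with $d(x,y)\le r:=r_{k+1}(x)$. Write $\preceq$ for $\preceq_{k+1}$, and put
$$\|v\|^2=\bar K_{k+1}(v),\qquad\bar D=D_{k+1}(x)+D_{k+1}(y).$$
Only pairs $(z,p)$ for which $B(z,r_z)$ contains $x$ or $y$ matter, and they have measure at most $C$. For these, $p$ is within $4r$ of both $x$ and $y$, and $D_{k+1}(p)\le2\bar D$. Proposition 7(1),(2) and (5) give, for $q\in\{x,y,p\}$,
$$K_{k+1}|_q(v)\le C\|v\|^2,\qquad K_k|_q(v)\le C\tau^{-1/3}\|v\|^2,\qquad\bar D\,g_{k+1}|_q(v)\le Cb^{-1}\|v\|^2.\tag{22}$$
Proposition 7(1),(3) gives
$$\xi_p\preceq Cr\bar D^{1/2}\quad\text{in the seminorm }(Q_{k+1}|_p)^{1/2}.\tag{23}$$

We now estimate the five terms in (21).

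*First term.* By Proposition 7(1),(2),
$$(g_{k+1}-g_k)(v)\preceq C_\tau\|v\|^2.$$

*Second term.* Apply (I2) to the pairs $(x,y)$, $(x,p)$ and $(y,p)$. Measuring distances in units of $r$ instead of $r_k$ gains a factor $\tau^{1/2}$, while (22) loses $\tau^{-1/3}$. So
$$\phi_z(S_k-S_k|_p)(v)\preceq CA\tau^{1/6}\|v\|^2.$$

*Third term.* By (18), (19), (23) and (22),
$$(\partial_v\phi_z)\Lambda_p(v,\xi_p)\preceq C_\tau Ab^{-1/2}\|v\|^2.$$

*Last two terms.* By (I3) and (22), $\partial_vF_k-\partial_vF_k(p)\preceq C\tau^{1/3}\|v\|$. By (18), (20), (22) and (23), $Y\preceq C_\tau A\kappa\|v\|$.

Altogether,
$$S_{k+1}(v)\preceq\big(C_\tau+CA\tau^{1/6}+C_\tau Ab^{-1/2}+C_\tau A\kappa+C_\tau A^2\kappa^2\big)\|v\|^2,$$
$$|\partial_vF_{k+1}(x)-\partial_vF_{k+1}(y)|\le(C\tau^{1/3}+C_\tau A\kappa)\,(d(x,y)/r)^{1/2}\|v\|.$$

Choose $\tau$ with $C\tau^{1/6}\le1/4$. Then choose $A\ge4C_\tau$, large enough for the case $k=0$. Then choose $b$ with $C_\tau b^{-1/2}\le1/4$. Finally take $\delta$ so small that $C_\tau(A\kappa+A^2\kappa^2)\le1/4$. Then (I2) and (I3) hold at level $k+1$. All these choices depend only on $m$.

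### Stopping

By Proposition 7(4) and (16), there is a first $k$ with $|g_k-g|\le\delta g$ and $|S_k|\le\delta g$ on $\Omega_k$. By (I1) and (16), $F=F_k$ has the required property. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

If $\delta=0$, then $M$ is round and we take $\mathcal F=f$. Otherwise let $F$ be the homogeneous map of Proposition 9, and let $F^\circ$ be its restriction to $M=\{|x|=1\}$. For $w\in TM$ and $a\in\mathbb R$,
$$|dF^\circ(w)+aF^\circ|=(1+O(\delta))\sqrt{|w|^2+a^2}.$$
Thus $|F^\circ|=1+O(\delta)$. The map $\mathcal F=F^\circ/|F^\circ|$ satisfies
$$|d\mathcal F(w)|=|F^\circ|^{-1}\min_a|dF^\circ(w)+aF^\circ|=(1+O(\delta))|w|.$$
So $\mathcal F$ is a covering of $S^n$, and hence a diffeomorphism. Integrating along curves gives the distance estimate.

The dimensional constants and the cutoff $\chi$ are fixed once and for all. After that, the construction involves no choices beyond $f$. Since $\lambda_{n+2}>\lambda_{n+1}$, any other choice is $Of$ with $O$ orthogonal and commuting with $\mathrm{diag}(a_i)$. This replaces $u$ by $Ou$ and each $F_k$ by $OF_k$. Applying this to $f\circ\iota$, for an isometry $\iota$, gives equivariance. ∎

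For the other two theorems we need an elementary lemma in the style of F. John.

**Lemma 10.** Let $B(x,4s)$ be a relatively compact ball in an $n$-manifold. Let $F:B(x,4s)\to\mathbb R^n$ be smooth, with all singular values of $dF$ in $[1/L,L]$, where $L\le1.1$. Then $F$ is $L$-bi-Lipschitz on $B(x,s)$, and $F(B(x,s))\supset B(F(x),s/L)$.

*Proof.* Lifting radial segments gives an $L$-Lipschitz inverse branch $\Psi:B(F(x),3s)\to B(x,4s)$. The set of $y\in B(x,2s)$ with $\Psi(F(y))=y$ is nonempty, open and closed. So it is all of $B(x,2s)$, and both claims follow. ∎

### Proof of Theorem B

Multiply distances by $10^4$. By [C2] and [CC1], the ball $B(p,5000)$ is then Gromov–Hausdorff close to a Euclidean ball and carries a harmonic $\varepsilon$-splitting map to $\mathbb R^n$. Volume convergence and Bishop–Gromov give the volume condition in (H). So (H) holds with a parameter that tends to $0$ with $\delta$. Apply the ball case of Proposition 9, and then Lemma 10. ∎

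### Proof of Theorem C

Let $M_i\to M_0$, with Gromov–Hausdorff approximations $\pi_i:M_i\to M_0$, and let $\eta$ be small. It suffices to find a $(1+C\eta)$-bi-Lipschitz diffeomorphism for large $i$, with $C$ depending only on $n$.

We use the following consequence of polarization. A map from a Euclidean ball of radius $s$ to $\mathbb R^n$ that changes distances by $O(\eta s)$ is within $O(\eta s)$ of an isometry.

Rescale all metrics by one large factor, so that balls of radius $10^6$ in $M_0$ are as nearly Euclidean as we need. Call a smooth map $\psi$ from an open subset of $M_0$ to $M_i$ *good* if its singular values are $1+O(\eta)$ and $d(\pi_i\psi,\mathrm{id})=O(\eta)$.

By volume convergence and Theorem B, for large $i$ every $q\in M_0$ has a good embedding $\psi_q:B(q,10)\to M_i$. It is the inverse of a chart, composed with a Euclidean isometry and normal coordinates. Its image contains $B(\psi_q(q),9)$.

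Split a maximal $1$-separated subset of $M_0$ into $J=J(n)$ classes, each $20$-separated. Put $c=1/(10J)$. Starting from the empty domain, we enlarge the domain of a good map $\psi:\Omega\to M_i$ one class at a time. Let
$$\Omega'=\{x:\overline B(x,5c)\subset\Omega\}.$$

For $q$ in the next class, read $h=\psi_q^{-1}\psi$ in normal coordinates on $\Omega\cap B(q,7)$. Take a smooth function $0\le s\le c$ with $|\nabla s|\le1$, equal to $c$ on $B(q,4)$ and supported in $B(q,5)$. With a radial mollifier $\varrho$ supported in the unit ball, define on $\Omega'\cap B(q,6)$
$$\tilde h(x)=\int h(x+s(x)z)\varrho(z)\,dz .$$
This map is smooth. The averaging preserves affine maps, so $|\tilde h-\mathrm{id}|=O(\eta)$. Its derivative is controlled as follows.

* Where $s(x)=0$, we have $\nabla s(x)=0$ and $d\tilde h=dh$.
* Where $s(x)>0$, Lemma 10 shows that $h$ is within $O(\eta s(x))$ of an isometry on $B(x,s(x))$. Differentiating the kernel shows that $d\tilde h(x)$ is within $O(\eta)$ of an orthogonal matrix.
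* On $B(q,4)$ we have $s=c$, so this isometry can be taken to be the identity. There $\tilde h$ is $O(\eta)$-close to the identity in $C^1$.

Let $\chi$ be a cutoff equal to $1$ on $B(q,3)$ and supported in $B(q,4)$. Use the map $\psi_q\circ(\chi\,\mathrm{id}+(1-\chi)\tilde h)$ on $(\Omega'\cap B(q,6))\cup B(q,2)$, and keep $\psi$ on the rest of $\Omega'$. This is a good map on $\Omega'\cup\bigcup_qB(q,2)$.

After $J$ steps, the domains have shrunk by at most $5cJ=1/2$ in total. We therefore have a good map $\psi:M_0\to M_i$, and it is a covering. If $\psi(x)=\psi(y)$, then $d(x,y)=O(\eta)$. Lemma 10, applied to $\psi_x^{-1}\psi$ on $B(x,4)$, then gives $x=y$. So $\psi$ is a $(1+C\eta)$-bi-Lipschitz diffeomorphism. ∎

## References

[A] E. Aubry, *Pincement sur le spectre et le volume en courbure de Ricci positive*, Ann. Sci. École Norm. Sup. 38 (2005).

[Ch] J. Cheeger, *Degeneration of Riemannian metrics under Ricci curvature bounds*, Lezioni Fermiane, Pisa, 2001.

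[CC1] J. Cheeger and T. H. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CC2], [CC3] J. Cheeger and T. H. Colding, *On the structure of spaces with Ricci curvature bounded below*, I and III, J. Differential Geom. 46 (1997) and 54 (2000).

[CJN] J. Cheeger, W. Jiang and A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).

[C1] T. H. Colding, *Shape of manifolds with positive Ricci curvature*, Invent. Math. 124 (1996).

[C2] T. H. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).

[HP] S. Honda and Y. Peng, *A note on the topological stability theorem from RCD spaces to Riemannian manifolds*, arXiv:2202.06500.

[JL] Y. Jiang and N. Li, *Curvature integral, volume ratio, bi-Lipschitz for spaces with curvature bounded below*, arXiv:2609.29982.

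[O] OpenAI, *Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces*, preprint, 25 September 2026, github.com/openai/math.

[OSY] Y. Otsu, K. Shiohama and T. Yamaguchi, *A new version of differentiable sphere theorem*, Invent. Math. 98 (1989).

[WZ] B. Wang and X. Zhao, *Canonical diffeomorphisms of manifolds near spheres*, arXiv:2109.14803.
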